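\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\opt}{\operatorname{opt}}
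\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SPS}{\Sigma\Pi\Sigma}

\title{Almost Polynomial Size Hitting Sets for\\ Depth-3 Multilinear Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct hitting sets of size $(ns)^{O((\log\log n)^4)}$ for depth-$3$ multilinear formulas with $n$ variables and top fan-in $s$. The construction works in every characteristic, places no restriction on $s$, and also hits the border of the class.

For formulas of size $\exp(n^\delta)$, our hitting set has size $\exp(O(n^\delta(\log\log n)^4))$. Oliveira, Shpilka and Volk obtained $\exp(\tilde O(n^{2/3+2\delta/3}))$, and no hitting set can be smaller than $\exp(\Omega(n^\delta))$. For formulas of polynomial size, our hitting set has size $n^{O((\log\log n)^4)}$. The construction also recovers a $2^{\Omega(n)}$ lower bound for the model, which answers a question of those authors in the case of depth $3$.

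The proof studies the set of monomials of the polynomial. Its main step uses spread families to show that if these monomials form a code of moderate distance, then every small Hamming ball contains few of them.
\end{abstract}

\tableofcontents

\section{Introduction}

A hitting set for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. Small hitting sets exist for every class computed by small arithmetic circuits, and constructing them explicitly is the black-box form of the polynomial identity testing (PIT) problem. Explicit hitting sets imply circuit lower bounds \cite{HS80,Agr05}. It is therefore natural to ask, for each model in which strong lower bounds are known, whether there are hitting sets of matching quality.

Depth-$3$ multilinear formulas are a basic test case. Exponential lower bounds for them go back to Nisan and Wigderson \cite{NW96} (see also \cite{RY09}), but the first subexponential hitting set came almost twenty years later, in the work of Oliveira, Shpilka and Volk \cite{OSV}. In this paper we give a hitting set for this model whose size is polynomial up to a factor of $(\log\log n)^4$ in the exponent.

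\subsection{Depth-3 Multilinear Formulas and Their Border}\label{sec:model}

A \emph{product term} is a product $L_1\cdots L_d$ of affine functions on pairwise disjoint sets of variables. Constant factors, including $0$, are allowed. A \emph{depth-$3$ multilinear formula} (or multilinear $\SPS$ formula) of top fan-in $s$ is a sum of $s$ product terms. Different terms may partition the variables in unrelated ways. The formula is \emph{set-multilinear} if they all respect one partition. The top fan-in is at most the size of the formula, so bounds in terms of $s$ are also bounds in terms of size.

Let $\F$ be a field with algebraic closure $\Fb$, and identify a multilinear polynomial in $x_1,\ldots,x_n$ with its vector of $2^n$ coefficients. We write $\cC_{n,s}$ for the Zariski closure of the set of sums of $s$ product terms over $\Fb$. This is the \emph{border} of the class. It contains every polynomial computed over $\F$ by a depth-$3$ multilinear formula of top fan-in at most $s$.

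\subsection{Polynomial Identity Testing}

Hitting sets of polynomial size are known when the top fan-in is constant, both for general depth-$3$ formulas \cite{SS12} and for multilinear depth-$4$ formulas \cite{SV18}. The exponent in these results grows with the top fan-in. For set-multilinear formulas of arbitrary top fan-in, quasi-polynomial hitting sets \cite{ASS13} were improved to size $(ns)^{O(\log\log s)}$ \cite{FSS14,GKS17}. Very recently, polynomial size hitting sets were found in characteristic zero for polynomials with a low-dimensional space of partial derivatives \cite{BLM26}. A single product term can already have exponentially many independent partial derivatives, and product terms with different partitions need not have small read-once branching programs in any common variable order. So these results do not cover our model.

For depth-$3$ multilinear formulas of size $2^{n^\delta}$, the hitting set of \cite{OSV} has size $2^{\tilde O(n^{2/3+2\delta/3})}$, which is nontrivial for $\delta<1/2$. Later, the lower bounds of Limaye, Srinivasan and Tavenas \cite{LST21} led to hitting sets of size $2^{n^{\epsilon}}$, for every $\epsilon>0$, for all constant-depth circuits of polynomial size in characteristic zero or large characteristic \cite{CKS19,LST21,AF22}.

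\subsection{Our Results}

Logarithms are to base $2$. Throughout the paper we set
\begin{equation}\label{eq:params}
\sigma=\lceil\log(2ns)\rceil,\qquad \ell=\lceil\log\log(4+n/\sigma)\rceil .
\end{equation}
In particular $\ell=O(\log\log n)$, whatever the value of $s$.

\begin{thm}\label{thm:main}
For every field $\F$ and all $n,s\ge1$, there is an explicit hitting set for $\cC_{n,s}$ of size
\[
2^{O(\sigma\ell^4)}\le(ns)^{O((\log\log n)^4)} .
\]
Its points lie in $\F^n$ if $|\F|\ge2^{c\sigma\ell^3}$, where $c$ is an absolute constant, and otherwise in any extension of $\F$ that is this large. It can be constructed in time $2^{O(\sigma\ell^4)}$.
\end{thm}

Time is measured in field operations. Over the rationals and over fixed finite fields the same bound holds for bit operations. In the parameters of \cite{OSV} we obtain the following.

\begin{cor}\label{cor:delta}
For every constant $0<\delta<1$, depth-$3$ multilinear formulas of size $2^{n^\delta}$ have an explicit hitting set of size $2^{O(n^\delta(\log\log n)^4)}$. Those of polynomial size have an explicit hitting set of size $n^{O((\log\log n)^4)}$.
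\end{cor}

For all $s\ge n$ the size in Theorem~\ref{thm:main} is $n^{o(\log s)}$. It is therefore below the quasi-polynomial cost of checking all monomials of degree $\log s$. In the other direction, the class contains every multilinear polynomial with $s$ monomials, so by linear algebra every hitting set has at least $\min(s,2^n)$ points. For $n\le s\le2^n$, the logarithm of the size of our hitting set is thus optimal up to a factor $O((\log\log n)^4)$. We do not know how to remove this factor, and polynomial size remains open.

The hitting set of \cite{OSV} implies a lower bound of $2^{\tilde\Omega(\sqrt n)}$. Its authors asked whether a hitting set could yield lower bounds as strong as those proved directly. For depth $3$, ours does.

\begin{cor}\label{cor:lower}
There is a constant $\epsilon>0$ such that, for every field $\F$ and all large $n$, the hitting set of Theorem~\ref{thm:main} yields a multilinear polynomial $f\in\F[x_1,\ldots,x_n]$ that is not in $\cC_{n,s}$ for any $s\le2^{\epsilon n}$. The coefficients of $f$ can be computed in time $2^{O(n)}$.
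\end{cor}

\subsection{Proof Overview}

Suppose that a nonzero $g\in\cC_{n,s}$ vanishes to order at most $D$ at a point $\alpha$. Then the lowest homogeneous part of $g(\alpha+x)$ is again in $\cC_{n,s}$, has degree at most $D$, and is all that we need to hit. We construct a set $\cT$ of $2^{O(\sigma\ell^3)}$ points such that every $g$ has a point of $\cT$ at which its multiplicity is much smaller than its degree. After $O(\ell)$ repetitions the degree is zero.

To bound the multiplicity, we view the monomials of $g$ as a family of subsets of $[n]$ and simplify this family by two operations. Taking a \emph{face} keeps the sets of minimum weight under a weight function from an explicit list. The set $\cT$ has to try every function in the list. A \emph{pin} keeps the sets that contain, or that avoid, one given element. Pins may be chosen with full knowledge of $g$, and each one adds $1$ to the bound on the multiplicity.

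Suppose that only $\sigma q$ elements are \emph{active}, in the sense that they belong to some sets of the family but not to all. A list of polynomial size then contains a weight function whose face is a code of distance about $\sigma/\log q$. Our main technical result, Proposition~\ref{prop:ball}, says that a code of this kind that comes from $\cC_{n,s}$ has few words in every small Hamming ball. The reason is as follows. Fix a linear cost function, pin $a$ elements, and take the cheapest remaining set. A rank argument shows that, as the pins vary, these optimal sets have at most $s\binom{|Z|+a}{a}$ different intersections with any fixed set $Z$. On the other hand, a ball with many words contains a spread subfamily. If $Z$ is a sparse random set, then most choices of pins are satisfied by a word that agrees with the center of the ball almost everywhere outside $Z$. Because of the distance of the code, such a word is determined by its intersection with $Z$. This produces too many intersections.

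We use the proposition in two ways. When the degree $D$ is close to $\sigma$ or smaller, the whole family lies in a small ball and hence is small. Pinning rare elements then replaces $q$ by $\sqrt q$. After $\ell$ rounds and at most $D/2$ pins, one more face isolates a single set. When $D$ is much larger than $\sigma$, we use a second rank bound, which says that the optimal sets cannot all be far from each other. Together with the proposition, it shows that $O(\sigma)$ pins replace $q$ by $q^{0.995}$, until $q$ is comparable to a power of $D/\sigma$. At that point it bounds the VC dimension of the family, and we get multiplicity about $\sqrt{D\sigma}$.

\subsection{Related Work}

\paragraph{The work of Oliveira, Shpilka and Volk \cite{OSV}:}
Their construction removes affine functions of large support by taking derivatives, hashes the variables into buckets, and uses an independent hitting set for branching programs in each bucket. The polynomial number of buckets is one source of their subexponential bound. Our pins are the derivatives and zero substitutions that they use, and we also choose them greedily. However, we apply them to the monomials of the polynomial and never simplify the formula itself.

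\paragraph{Isolation and concentration:}
Passing to successive faces, so that more and more distant pairs of monomials are separated, is the method of Fenner, Gurjar and Thierauf \cite{FGT16} for bipartite matching. It is related to the basis isolation of Agrawal, Gurjar, Korwar and Saxena \cite{AGKS15}. Shifting a polynomial to expose a monomial of low degree is due to Agrawal, Saha and Saxena \cite{ASS13}; see also \cite{FSS14}.

\paragraph{Rank measures and spread families:}
Our first rank bound is a variant of the skewed partial derivatives of Kayal, Nair and Saha \cite{KNS20}, who used them to prove lower bounds for this model. The second is a variant of the affine projections of partial derivatives of Garg, Kayal and Saha \cite{GKS20}. The fact that a random set nearly contains a member of a spread family comes from \cite{ALWZ21,FKNP21}. We prove the version that we need by the minimal fragment argument of Park and Pham \cite{PP24}.

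\subsection{Organization}

Section~\ref{sec:prelim} introduces pins and faces and collects the standard tools. Section~\ref{sec:rank} proves the two rank bounds, which are the only place where the formula is analyzed. Section~\ref{sec:ball} proves the bound for Hamming balls, and Section~\ref{sec:mult} uses it to find points of low multiplicity. We construct the hitting set in Section~\ref{sec:hit}, derive the lower bound in Section~\ref{sec:lower}, and end with open questions in Section~\ref{sec:open}. No attempt is made to optimize the constants.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Basic Definitions}

We fix $n$ and $s$, write $\cC=\cC_{n,s}$, and work over $\Fb$. For $m\subseteq[n]$ let $x^m=\prod_{b\in m}x_b$. The \emph{support} $\supp(g)$ of a multilinear polynomial $g$ is the family of sets $m$ such that $x^m$ has a nonzero coefficient in $g$. For $\cB\subseteq\supp(g)$, we let $g_\cB$ be the sum of the terms of $g$ indexed by $\cB$. The \emph{multiplicity} $\mult_\alpha(g)$ of a nonzero $g$ at $\alpha$ is the least degree of a monomial of $g(\alpha+x)$. We write $\one$ for the all-ones vector.

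The \emph{distance} between two sets is the size of their symmetric difference $m\sd m'$. For a family $\cA$ and a set $S$, we let $\cA_S=\{m\in\cA:S\subseteq m\}$. An element is \emph{active} in $\cA$ if it belongs to some member of $\cA$ but not to all. The family $\cA$ \emph{shatters} $S$ if every subset of $S$ equals $m\cap S$ for some $m\in\cA$.

We use the standard estimates $\sum_{i\le a}\binom Ni\le(eN/a)^a$ for $1\le a\le N$, and $\sum_{i\le a}\binom Ni\le\binom{N+a}{a}$.

\subsection{Pins and Faces}

\begin{define}[Pins]
A \emph{pin} on $b\in[n]$ is one of the two conditions ``$b\in m$'' and ``$b\notin m$''. Applying a pin to a family keeps the members that satisfy it. The corresponding operators on multilinear polynomials are $x_b\partial_{x_b}$ and $1-x_b\partial_{x_b}$. For a set $v$ of pins, $\theta_v$ is the product of their operators, so that $\theta_vg$ consists of the terms of $g$ that satisfy $v$. We call $v$ \emph{feasible} for a family if some member satisfies it.
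\end{define}

\begin{define}[Faces]
For $w\in\Z^n$, the \emph{weight} of $m$ is $w(m)=\sum_{b\in m}w(b)$. The \emph{$w$-face} of a nonempty family consists of its members of minimum weight.
\end{define}

We call a family \emph{admissible} if it is the support of a nonzero polynomial in $\cC$. The next lemma shows that feasible pins and faces preserve admissibility.

\begin{lem}\label{lem:closure}
Let $g\in\cC$ be nonzero. Then $\cC$ contains $\theta_vg$ for every set $v$ of pins, $g(\alpha+x)$ for every $\alpha\in\Fb^n$, and $g_\cB$ for every face $\cB$ of $\supp(g)$.
\end{lem}

\begin{proof}
Pin operators, shifts, scalings of the variables and multiplication by a scalar are linear maps that send product terms to product terms. Hence they preserve $\cC$. Let $\cB$ be the $w$-face, and let $w_0$ be the weight of its members. The expression $\tau^{-w_0}g(\tau^{w(1)}x_1,\ldots,\tau^{w(n)}x_n)$ is a polynomial in $\tau$, and it lies in $\cC$ for every $\tau\ne0$. Since $\cC$ is closed, its value $g_\cB$ at $\tau=0$ lies in $\cC$ as well.
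\end{proof}

\begin{define}[Orders and Optimal Sets]
An \emph{order} is a vector $\omega\in\Z^n$ under which all subsets of $[n]$ have different weights. Given a family, an order and a feasible set $v$ of pins, $\opt(v)$ is the member of least weight that satisfies $v$.
\end{define}

Any rational weight function can be refined to an order: clear denominators, multiply by $2^n$, and add $2^{b-1}$ to the weight of $b$. Orders are used only in the analysis.

\subsection{Weights Modulo a Prime}

The construction uses the following weights, which go back to \cite{FKS84}. For an integer $p\ge2$, let $w_p(b)\in\{0,\ldots,p-1\}$ be $2^{b-1}$ modulo $p$. We say that taking the $w_p$-face is a step of \emph{cost} $\log(np)$. From now on, a face with a stated cost is always of this form.

\begin{lem}\label{lem:weights}
For any $M\ge1$ nonzero vectors in $\{-1,0,1\}^n$, there is a $p$ with $\log(np)\le2\log M+3\sigma$ such that $w_p$ is orthogonal to none of them. In particular, a family with $M$ members has a face of cost at most $4\log M+3\sigma$ that consists of a single member.
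\end{lem}

\begin{proof}
For each of the vectors $u$, the integer $\sum_bu_b2^{b-1}$ is nonzero and has absolute value less than $2^n$. The product of these integers has fewer than $nM$ prime divisors. So one of the first $nM$ primes divides none of them, and this prime $p$ is at most $4(nM)^2$. For the last statement, use the differences of the indicator vectors of the members.
\end{proof}

\subsection{Spread Families}

The following lemma and its proof follow \cite{PP24}.

\begin{lem}\label{lem:spread}
Let $\cG$ be a nonempty family of $d$-subsets of $U$ such that $|\cG_S|\le\Lambda\kappa^{-|S|}|\cG|$ for all $S\subseteq U$. Let $W$ contain each element of $U$ independently with probability $\rho\in(0,1)$. Then for every $t\ge0$,
\[
\Pr\big[\,|H\setminus W|>t\text{ for all }H\in\cG\,\big]\le\Lambda\sum_{i>t}\binom di(\rho\kappa)^{-i}.
\]
\end{lem}

\begin{proof}
For each $Y\subseteq U$ that contains a member of $\cG$, fix such a member $\chi(Y)$. Choose $H\in\cG$ uniformly and independently of $W$. Among the members $H'\subseteq H\cup W$, choose one for which $T=H'\setminus W$ is smallest. Then $T\subseteq H$, and the event in the statement implies $|T|>t$.

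Let $Y=W\cup T$, which contains $H'$. The member $\chi(Y)$ is contained in $H\cup W$ and satisfies $\chi(Y)\setminus W\subseteq T$. By minimality, $T\subseteq\chi(Y)$. Summing over the possible values $Y_0$ of $Y$ and $T_0$ of $T$ gives
\[
\Pr[|T|=i]\le\sum_{Y_0}\ \sum_{\substack{T_0\subseteq\chi(Y_0)\\|T_0|=i}}\Pr[W=Y_0\setminus T_0]\cdot\Pr[T_0\subseteq H]
\le\sum_{Y_0}\Pr[W=Y_0]\,\rho^{-i}\binom di\Lambda\kappa^{-i}.
\]
The lemma follows by summing over $i>t$.
\end{proof}

\section{Two Rank Bounds for Depth-3 Formulas}\label{sec:rank}

In this section we show that the optimal sets of an admissible family are highly constrained. For a map $\pi:[n]\to\{0,\ldots,k\}$, the \emph{histogram} of a set $m$ is the vector $(|m\cap\pi^{-1}(i)|)_{1\le i\le k}$.

\begin{lem}\label{lem:rank}
Fix an admissible family and an order.
\begin{enumerate}[(i)]
\item Let $Z\subseteq[n]$. As $v$ ranges over the feasible sets of at most $a$ pins, $\opt(v)\cap Z$ takes at most $s\binom{|Z|+a}{a}$ values.
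\item Let $R\subseteq[n]$ have size $r$, and let $\pi:[n]\to[k]$. As $v$ ranges over the feasible sets of pins on elements of $R$, the histogram of $\opt(v)$ takes at most $s\binom{r+k}{k}$ values.
\end{enumerate}
\end{lem}

\begin{proof}
Let the family be $\supp(g)$ with $g\in\cC$, and let $\omega$ be the order. In part (i), put $k=|Z|$ and let $\pi$ map $Z$ bijectively to $[k]$ and all other elements to $0$. In both parts we then have to count histograms. Let $V$ be the relevant collection of sets of pins.

Introduce variables $y_1,\ldots,y_n,z_1,\ldots,z_k$, and put $z_0=1$ and $\K=\Fb(y_1,\ldots,y_n)$. Let $\varphi$ be the substitution $x_b\mapsto y_bz_{\pi(b)}$. For a multilinear polynomial $f$, define
\[
\Gamma(f)=\dim_\K\operatorname{span}_\K\{\varphi(\theta_vf):v\in V\}.
\]

We claim that the number of histograms is at most $\Gamma(g)$. Take $v_1,\ldots,v_M\in V$ whose optimal sets have distinct histograms. Give $y_b$ weight $\omega(b)$, and give the $z$-variables weight $0$. The part of least weight of $\varphi(\theta_{v_i}g)$ is a single term, whose $z$-exponent is the histogram of $\opt(v_i)$. Consider a combination $\sum_ic_i(y)\varphi(\theta_{v_i}g)$ with polynomial coefficients that are not all zero. The parts of least weight of its nonzero summands have distinct $z$-exponents, so they cannot cancel. This proves the claim.

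The measure $\Gamma$ is subadditive. Also, an upper bound on $\Gamma(f)$ is a Zariski closed condition on $f$, since it says that certain minors vanish identically in $y$. It therefore suffices to prove the bounds, without the factor $s$, for a nonzero product term $T=L_1\cdots L_d$. Observe that $\theta_vT$ is either zero or is obtained by replacing each factor that contains a pinned variable with an affine function of the variables of that factor.

In part (i), suppose that $L_j$ has $n_j$ variables indexed by $Z$. The images under $\varphi$ of the affine functions of the variables of $L_j$ span a $\K$-space of dimension $n_j+1$. Extend $\varphi(L_j)$ to a basis of this space by $n_j$ new elements. Each $\varphi(\theta_vT)$ is a combination of products of basis elements, one for each $j$, in which at most $a$ new elements occur. Since $\sum_jn_j\le|Z|$, there are at most $\binom{|Z|+a}{a}$ such products.

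In part (ii), let $T'$ be the product of the factors that have no variable indexed by $R$. There are at most $r$ other factors. So each $\varphi(\theta_vT)$ is $\varphi(T')$ times a polynomial of degree at most $r$ in $z_1,\ldots,z_k$, and $\Gamma(T)\le\binom{r+k}{k}$.
\end{proof}

We use part (ii) only through the following consequence.

\begin{lem}\label{lem:cluster}
Fix an admissible family and an order. Let $r\ge220\sigma$ be a multiple of $20$, and let $b_1,\ldots,b_r$ be distinct elements of some member. For $A\subseteq[r]$, let $v_A$ consist of the pins ``$b_j\in m$'' for $j\in A$. Then there are $A,A'\subseteq[r]$ with
\[
|A\setminus A'|\ge r/20\qquad\text{and}\qquad|\opt(v_A)\sd\opt(v_{A'})|\le2^{17}r .
\]
\end{lem}

\begin{proof}
By the Gilbert--Varshamov bound, there are $M=2^{r/2}$ subsets of $[r]$ at pairwise distance at least $r/10$. Any two of them satisfy the first condition in one of the two directions. So if the lemma fails, their $M$ optimal sets are at pairwise distance more than $2^{17}r$.

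Put $k=r/20\ge11$ and $\lambda=2^{20}$, so that $2k\lambda\le2^{17}r$. Choose $\pi:[n]\to[k]$ uniformly at random. For any two of the optimal sets, there are $k\lambda$ elements of one that are missing from the other. Condition on the values of $\pi$ at all other elements. The two histograms agree only if these $k\lambda$ elements have one prescribed histogram. By Stirling's formula, this has probability at most
\[
\frac{(k\lambda)!}{(\lambda!)^kk^{k\lambda}}\le\frac{e\sqrt{k\lambda}}{(2\cdot3.14\,\lambda)^{k/2}}\le\lambda^{-k/2}=\frac1M .
\]
The expected number of agreeing pairs is at most $M/2$, so some $\pi$ gives at least $M/2$ distinct histograms. Lemma~\ref{lem:rank}(ii) now yields
\[
2^{r/2-1}\le s\binom{r+k}{k}\le s(21e)^{r/20}\le s\,2^{0.3r}.
\]
Hence $r\le5\log(2s)\le5\sigma$, a contradiction.
\end{proof}

\section{Reducing the Number of Monomials in a Hamming Ball}\label{sec:ball}

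We now prove the main technical result.

\begin{prop}\label{prop:ball}
Let $h\ge1$ be an integer and let $\kappa\ge2^{96}$ be real. Let $\cA$ be an admissible family with exactly $N=\sigma\kappa^h$ active elements. Then $\cA$ has a face $\cB$ of cost $O(h^2\sigma)$ such that, for every $c\subseteq[n]$ and every $0\le D\le\sigma\kappa^{1/16}$,
\[
|\{m\in\cB:|m\sd c|\le D\}|\le\kappa^D\,2^{140h^2\sigma}.
\]
\end{prop}

\begin{proof}
Let $X$ be the set of active elements of $\cA$, and put
\[
a=\lceil16\sigma/\log\kappa\rceil,\qquad t=10ha,\qquad\Lambda=\binom Na,\qquad\rho=\kappa^{-1/2}.
\]
Since $\kappa\le n\le2^\sigma$, we have $a\log\kappa\le17\sigma$, and in particular $a\le\sigma$. We also record that
\begin{equation}\label{eq:basic}
\frac\sigma a\le\frac{\log\kappa}{16}\le\kappa^{1/16},\qquad(2s)^{1/a}\le2^{\sigma/a}\le\kappa^{1/16},\qquad\Lambda\le\Big(\frac{eN}{a}\Big)^a<\kappa^{2ha}.
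\end{equation}

\paragraph{Step 1 (choosing the face):}
We have $4t\le40h\sigma\le N$. The number of vectors in $\{-1,0,1\}^X$ with at most $4t$ nonzero entries is at most
\[
\Big(\frac{2eN}{4t}\Big)^{4t}\le\kappa^{8ht}=\kappa^{80h^2a}\le2^{1360h^2\sigma}.
\]
Apply Lemma~\ref{lem:weights} to the nonzero ones. We get a face $\cB$ of cost $O(h^2\sigma)$ in which any two members are at distance more than $4t$. By Lemma~\ref{lem:closure}, $\cB$ is admissible.

\paragraph{Step 2 (an extremal subfamily):}
A \emph{configuration} is a pair $(c,\cF)$, where $c\subseteq[n]$ and $\cF$ is a nonempty family of subsets of $X$, all of the same size $d\le\sigma\kappa^{1/16}$, such that $c\sd H\in\cB$ for every $H\in\cF$. Let $U$ be the union of the members of $\cF$, and define
\[
\Phi(c,\cF)=|\cF|\cdot\kappa^{-d}\cdot\max(|U|,\sigma)^{-8ha}.
\]
Fix a configuration $(c,\cF)$ that maximizes $\Phi$. We will show that $|\cF|\le\kappa^d$.

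This suffices. Indeed, it gives $\Phi\le\sigma^{-8ha}$ for all configurations. So every configuration with sets of size $d'$ has at most $\kappa^{d'}(N/\sigma)^{8ha}\le\kappa^{d'}2^{136h^2\sigma}$ members. All members of $\cB$ agree outside $X$, and changing the center of a ball to agree with them there only decreases distances. The members at each distance $d'\le D$ from the new center, if there are any, form a configuration. Summing over $d'$ proves the proposition.

Assume from now on that $|\cF|>\kappa^d$. Then $\cF$ has at least two members, so $2d>4t$, and in particular $d\ge a$. From $\kappa^d<\binom{|U|}{d}\le(e|U|/d)^d$ we get $|U|>d\kappa/e$. Together with \eqref{eq:basic}, this gives
\begin{equation}\label{eq:sizes}
a\le\rho|U|,\qquad d/a\le\kappa^{1/8}.
\end{equation}
If $\cF_S$ is nonempty, then $(c\sd S,\{H\setminus S:H\in\cF_S\})$ is a configuration whose union is contained in $U$. By maximality,
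\begin{equation}\label{eq:spread}
|\cF_S|\le\kappa^{-|S|}|\cF|\qquad\text{for all }S .
\end{equation}

Next we prune $\cF$. As long as some $a$-set lies in at least one, but fewer than $|\cF|/\Lambda$, of the remaining members, delete those members. Each $a$-subset of $X$ is used at most once, so the family $\cG$ that remains is nonempty. Let $\cS$ be the collection of $a$-sets that lie in a member of $\cG$. By construction,
\begin{equation}\label{eq:star}
|\cG_S|\ge|\cF|/\Lambda\qquad\text{for all }S\in\cS .
\end{equation}

\paragraph{Step 3 (a random set):}
Let $W$ contain each element of $U$ independently with probability $\rho$. Call $S\in\cS$ \emph{good} if some $H\in\cG_S$ has $|H\setminus W|\le t$. By \eqref{eq:spread} and \eqref{eq:star}, the family $\cG_S$ satisfies the hypothesis of Lemma~\ref{lem:spread}. For $i>t$, \eqref{eq:sizes} gives $\binom di\le(ed/a)^i\le\kappa^{i/4}$. So $S$ fails to be good with probability at most
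\[
\Lambda\sum_{i>t}\kappa^{i/4}\kappa^{-i/2}\le\kappa^{2ha}\kappa^{-t/4}=\kappa^{-ha/2}\le\frac14 .
\]
By Markov's inequality, $|W|>4\rho|U|$ with probability at most $1/4$. Hence we can fix $W$ with $|W|\le4\rho|U|$ for which at least half of the sets in $\cS$ are good.

\paragraph{Step 4 (applying the rank bound):}
Up to an additive constant, the function
\[
\omega(m)=\frac{|(m\sd c)\setminus W|}{t}+\frac{|m\sd c|}{d}
\]
is a rational weight function. Refine it to an order. For a good $S$, let $m_S$ be the optimal member of $\cB$ under the $a$ pins that require $S\subseteq m\sd c$. Goodness provides a member that satisfies these pins and has $\omega\le2$. Therefore
\[
|(m_S\sd c)\setminus W|\le2t\qquad\text{and}\qquad|m_S\sd c|\le2d .
\]
By the first inequality, if $m_S$ and $m_{S'}$ agree on $W$, then they are at distance at most $4t$, and so they are equal. Lemma~\ref{lem:rank}(i) thus shows that there are at most $s\binom{|W|+a}{a}$ distinct sets $m_S$. By the second inequality, each of them arises from at most $\binom{2d}{a}$ sets $S$. Using \eqref{eq:basic} and \eqref{eq:sizes}, we obtain
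\begin{equation}\label{eq:shadow}
a!\,|\cS|\le2s\,(|W|+a)^a\Big(\frac{2ed}{a}\Big)^a\le\Big(\kappa^{1/16}\cdot5\rho|U|\cdot2e\kappa^{1/8}\Big)^a\le\Big(\tfrac12\kappa^{-1/4}|U|\Big)^a .
\end{equation}
The last step uses $\kappa^{1/16}\ge64>20e$.

\paragraph{Step 5 (a better configuration):}
The left side of \eqref{eq:shadow} counts the sequences of $a$ distinct elements that lie in a common member of $\cG$. Build such a sequence one element at a time. By \eqref{eq:shadow}, there is a set $T$ with $|T|<a$ and $\cG_T\ne\emptyset$ that can be extended in at most $\frac12\kappa^{-1/4}|U|$ ways. So the union $U'$ of the members of $\cG_T$ satisfies
\[
|U'|\le a+\tfrac12\kappa^{-1/4}|U|\le\kappa^{-1/4}|U| .
\]
We also have $\sigma\le a\kappa^{1/16}\le\kappa^{-1/4}|U|$. Finally, $T$ is contained in a set of $\cS$, so $|\cG_T|\ge|\cF|/\Lambda$ by \eqref{eq:star}. It follows that
\[
\Phi(c,\cG_T)\ge\Lambda^{-1}\kappa^{2ha}\,\Phi(c,\cF)>\Phi(c,\cF),
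\]
which contradicts the choice of $(c,\cF)$.
\end{proof}

\section{Reducing the Multiplicity}\label{sec:mult}

In this section we construct the set $\cT$ from the overview. We first explain how pins and faces bound multiplicities, and then treat high and low degrees separately.

\subsection{From Pins and Faces to Multiplicities}

\begin{construct}[Shift points]\label{con:T}
Let $B$ be a positive integer, and fix distinct field elements $\gamma_1,\ldots,\gamma_{2^B}$. Consider every sequence $(p_1,\ldots,p_u)$ of integers $p_j\ge2$ with $\sum_j\log(np_j)\le B$, including the empty sequence. For each choice of $\tau_j\in\{\gamma_1,\ldots,\gamma_{np_j}\}$, $1\le j\le u$, put in $\cT_B$ the point $\alpha(\tau)$ with coordinates
\[
\alpha(\tau)_b=\prod_{j=1}^u\tau_j^{w_{p_j}(b)} .
\]
\end{construct}

Each sequence contributes at most $2^B$ points and satisfies $2^{2B}\prod_jp_j^{-2}\ge1$. The number of sequences is therefore at most $2^{2B}\sum_{u\ge0}(\sum_{p\ge2}p^{-2})^u\le3\cdot2^{2B}$. Hence $|\cT_B|\le3\cdot2^{3B}$.

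\begin{lem}\label{lem:mult}
Let $g$ be a nonzero multilinear polynomial. Suppose that at most $\mu$ pins, interleaved with faces of total cost at most $B$, turn $\supp(g)$ into a nonempty family $\cB$ that shatters no set of size more than $\nu$. Then $\mult_\alpha(g)\le\mu+\nu$ for some $\alpha\in\cT_B$.
\end{lem}

\begin{proof}
Let $x^S$ be a monomial of least degree in $g_\cB(\one+x)$, and let $\eta\ne0$ be its coefficient. Setting the variables outside $S$ to $1$ in $g_\cB$ gives $\eta\prod_{b\in S}(x_b-1)$. This polynomial contains all $2^{|S|}$ monomials, so $\cB$ shatters $S$, and $|S|\le\nu$. Add the pins ``$b\in m$'' for $b\in S$. The resulting family $\cB_S$ satisfies $g_{\cB_S}(\one)=\eta$.

If a face followed by a pin leaves a nonempty family, then the pin followed by the face for the same weight leaves the same family. So we may apply all pins first. Let $v$ be the set of these pins, and let $p_1,\ldots,p_u$ be the moduli of the faces. Then $\cB_S$ consists of the members of $\supp(\theta_vg)$ for which $(w_{p_1}(m),\ldots,w_{p_u}(m))$ is lexicographically least. It follows that $\eta$ is a coefficient of $(\theta_vg)(\alpha(\tau))$, viewed as a polynomial in $\tau_1,\ldots,\tau_u$. This nonzero polynomial has degree less than $np_j$ in $\tau_j$. Hence $(\theta_vg)(\alpha)\ne0$ for some $\alpha\in\cT_B$.

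Each pin operator lowers the multiplicity at $\alpha$ by at most one. Thus $\mult_\alpha(g)\le|v|\le\mu+\nu$.
\end{proof}

\subsection{Polynomials of High Degree}

In this subsection we fix
\[
h=10^8,\qquad r=140h^2\sigma,\qquad q_0=2^{1280h}.
\]

\begin{lem}\label{lem:high}
Let $\cA$ be an admissible family with exactly $\sigma q$ active elements, where $q\ge q_0$. Then $\cA$ has a face $\cB$ of cost $O(\sigma)$ with the following properties.
\begin{enumerate}[(i)]
\item $\cB$ shatters no set of size more than $\sigma q^{1/6}$.
\item If all members of $\cB$ have size at most $\sigma q^{1/3}$, then some feasible set of fewer than $r$ pins leaves at most $\sigma q^{0.995}$ active elements.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cB$ be the face given by Proposition~\ref{prop:ball} with $\kappa=q^{1/h}\ge2^{1280}$. We have $2^{17}r\le2^{80}\sigma\le\sigma\kappa^{1/16}$, so
\begin{equation}\label{eq:ballbound}
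\text{every ball of radius $2^{17}r$ contains at most $(2\kappa^{2^{17}})^r$ members of $\cB$.}
\end{equation}
For a tuple $\mathbf b=(b_1,\ldots,b_r)$ and $A\subseteq[r]$, let $v_A(\mathbf b)$ consist of the pins ``$b_j\in m$'' for $j\in A$. Both parts follow from one claim.

\medskip\noindent\emph{Claim.} Let $R_1,\ldots,R_r$ be disjoint sets of size $Q\ge q^{1/10}$ with union $R$, and fix an order. Let $\cV\subseteq R_1\times\cdots\times R_r$. Suppose that every $\mathbf b\in\cV$ is contained in a member of $\cB$, and that $|\opt(v_A(\mathbf b))\cap R|\le r\sqrt Q$ for all $\mathbf b\in\cV$ and $A\subseteq[r]$. Then $|\cV|<Q^{0.99r}$.
\medskip

Suppose that $|\cV|\ge Q^{0.99r}$. Lemma~\ref{lem:cluster} assigns a pair $(A,A')$ to each tuple, and at least a $4^{-r}$ fraction of the tuples get the same pair. Let $E=A\setminus A'$ and $k=|E|\ge r/20$. At least $4^{-r}Q^{k-0.01r}$ of these tuples agree in all coordinates outside $E$. They share the set $c=\opt(v_{A'}(\mathbf b))$, and all their sets $\opt(v_A(\mathbf b))$ are within distance $2^{17}r$ of $c$. By the AM--GM inequality, a set $m$ can equal $\opt(v_A(\mathbf b))$ for at most
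\[
\prod_{j\in E}|m\cap R_j|\le\Big(\frac{r\sqrt Q}{k}\Big)^k\le2^rQ^{k/2}
\]
of these tuples. So the ball around $c$ contains at least $8^{-r}Q^{0.015r}\ge(\kappa^{150000}/8)^r$ members. Since $2^{17}=131072$, this contradicts \eqref{eq:ballbound} and proves the claim.

For (i), let $Q=\lceil q^{1/10}\rceil$, so that $rQ\le\sigma q^{1/6}$. Suppose that $\cB$ shatters a set $R$ of size $rQ$. Split $R$ into $r$ equal parts, and use an order that refines the weight $|m\cap R|$. Then $\opt(v_A(\mathbf b))\cap R=\{b_j:j\in A\}$ for every tuple $\mathbf b$. The claim applies to the set of all $Q^r$ tuples, a contradiction.

For (ii), let $X$ be the set of the $N=\sigma q$ active elements of $\cA$, and suppose that the conclusion fails. Then every nonempty $\cB_T$ with $|T|<r$ has more than $\sigma q^{0.995}$ active elements, and all of them are in $X\setminus T$. So at least $(\sigma q^{0.995})^r$ sequences of $r$ distinct elements of $X$ are contained in members of $\cB$. Let $Q=\lfloor N/r\rfloor\ge q^{2/3}$, and choose disjoint sets $R_1,\ldots,R_r\subseteq X$ of size $Q$ uniformly at random. Each sequence lies in $R_1\times\cdots\times R_r$ with probability at least $(Q/N)^r$. For some choice, the product therefore contains at least $(q^{-0.005}Q)^r\ge Q^{0.99r}$ of the sequences. All members of $\cB$ have size at most $\sigma q^{1/3}\le r\sqrt Q$, so this contradicts the claim, for any order.
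\end{proof}

\begin{prop}\label{prop:high}
There are an absolute integer constant $c_1\ge16$ and a value $B=O(\sigma\ell)$ such that every nonzero $g\in\cC$ of degree at most $D$ has a point $\alpha\in\cT_B$ with
\[
\mult_\alpha(g)\le\sqrt{D\sigma}+c_1\ell\sigma .
\]
\end{prop}

\begin{proof}
Start with $\supp(g)$, and let $\sigma q$ denote the number of active elements of the current family. As long as $q>\max(q_0,(D/\sigma)^3)$, take the face and the pins of Lemma~\ref{lem:high}(ii). Each round replaces $q$ by at most $q^{0.995}$. Initially $q\le n/\sigma\le2^{2^\ell}$, so there are $O(\ell)$ rounds. They use $O(\ell\sigma)$ pins and faces of total cost $O(\ell\sigma)$.

If $q\le q_0$ at the end, then the family shatters no set of size more than $\sigma q_0$, because every element of a shattered set is active. Otherwise $q_0<q\le(D/\sigma)^3$. By Lemma~\ref{lem:high}(i), one more face gives a family that shatters no set of size more than $\sigma q^{1/6}\le\sqrt{D\sigma}$. In both cases we conclude by Lemma~\ref{lem:mult}.
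\end{proof}

\subsection{Polynomials of Low Degree}

When the degree is close to $\sigma$ or smaller, we can no longer afford $\sigma$ pins in each round. We use Proposition~\ref{prop:ball} with a larger $h$ instead.

\begin{prop}\label{prop:low}
There is a value $B=O(\sigma\ell^3)$ such that the following holds for every nonzero $g\in\cC$ of degree at most $D$.
\begin{enumerate}[(i)]
\item If $D\le2c_1\ell\sigma$, then $\mult_\alpha(g)\le D/2$ for some $\alpha\in\cT_B$.
\item If $D\le\sigma/2^\ell$, then $g(\alpha)\ne0$ for some $\alpha\in\cT_B$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), by Lemma~\ref{lem:mult} it suffices to reduce $\supp(g)$ to a single set using at most $D/2$ pins and faces of total cost $O(\sigma\ell^3)$. Put
\[
h=16\ell,\qquad\kappa_1=\max\big(2^{96},(2c_1\ell)^{16}\big).
\]
Let $\sigma q$ be the number of active elements of the current family. As long as $q\ge\kappa_1^h$, perform the following round.

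Let $\kappa=q^{1/h}$, so that $D\le\sigma\kappa^{1/16}$. Take the face $\cB$ of Proposition~\ref{prop:ball}, at cost $O(\sigma\ell^2)$. All its members lie in the ball of radius $D$ around the empty set, so $|\cB|\le\kappa^D2^{140h^2\sigma}$. If $\kappa^D\le2^{140h^2\sigma}$, then Lemma~\ref{lem:weights} isolates a single member at cost $O(\sigma\ell^2)$, and we are done. Otherwise
\[
|\cB|\le\kappa^{2D}=q^{2D/h}.
\]
The members have size at most $D$. So whenever the family has more than $Dq^{1/4}$ active elements, some active element $b$ belongs to less than a $q^{-1/4}$ fraction of the members. Apply the pin ``$b\in m$'', which leaves a nonempty family, and repeat with the same value of $q$. This can happen at most $8D/h=D/(2\ell)$ times. The round ends with at most $Dq^{1/4}\le\sigma\sqrt q$ active elements.

Each round replaces $q$ by at most $\sqrt q$, and initially $q\le2^{2^\ell}$. Hence there are at most $\ell$ rounds. They use at most $D/2$ pins and faces of total cost $O(\sigma\ell^3)$. After the last round, the number $N$ of active elements is less than $\sigma\kappa_1^h$. A member is determined by its active elements. So, with $D_1=2c_1\ell\sigma$, the number of members is at most
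\[
\binom{N+D_1}{D_1}\le\big(e(1+\kappa_1^h)\big)^{D_1}=2^{O(\sigma\ell^2\log(2\ell))}.
\]
One more face, of cost $O(\sigma\ell^3)$, isolates a single member.

For (ii), the function $y\mapsto y\log(e(1+n/y))$ is increasing for $y>0$. Therefore
\[
\log|\supp(g)|\le\frac{\sigma}{2^\ell}\log\Big(e\Big(1+\frac{2^\ell n}{\sigma}\Big)\Big)\le\frac{\sigma}{2^\ell}\,(2+\ell+2^\ell)\le3\sigma .
\]
A single face of cost $O(\sigma)$ isolates a member, and Lemma~\ref{lem:mult} applies with $\mu=\nu=0$.
\end{proof}

\section{Hitting Set for Depth-3 Multilinear Formulas}\label{sec:hit}

We now combine the results of the previous section. Fix $B=O(\sigma\ell^3)$ with $B\ge\sigma$ that is large enough for both Proposition~\ref{prop:high} and Proposition~\ref{prop:low}. Define $D_0=n$ and
\[
D_{i+1}=\begin{cases}
\sqrt{D_i\sigma}+c_1\ell\sigma&\text{if }D_i>2c_1\ell\sigma,\\
D_i/2&\text{if }\sigma/2^\ell<D_i\le2c_1\ell\sigma,\\
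0&\text{if }D_i\le\sigma/2^\ell .
\end{cases}
\]
By the two propositions, every nonzero $g\in\cC$ of degree at most $D_i$ has multiplicity at most $D_{i+1}$ at some point of $\cT_B$.

\begin{lem}\label{lem:phases}
We have $D_J=0$ for some $J=O(\ell)$.
\end{lem}

\begin{proof}
Let $y_i=D_i/\sigma$, so that $y_0\le2^{2^\ell}$. As long as $y_i>(c_1\ell)^2$, we have $y_{i+1}\le2\sqrt{y_i}\le y_i^{3/4}$. So within $3\ell$ steps we reach $y_i\le(c_1\ell)^2$, and after at most one more step $y_i\le2c_1\ell$. Then $O(\ell)$ halvings give $y_i\le2^{-\ell}$, and the next value is $0$.
\end{proof}

\begin{construct}[Hitting set for multilinear $\SPS$ formulas]\label{con:H}
Let $\cT_B$ and $\gamma_1,\gamma_2,\ldots$ be as in Construction~\ref{con:T}, and let $J$ be as in Lemma~\ref{lem:phases}. Put $\cH_J=\{0\}$. For $i=J-1,\ldots,0$, define
\[
\cH_i=\{\alpha+\gamma_j\beta\ :\ \alpha\in\cT_B,\ 1\le j\le n+1,\ \beta\in\cH_{i+1}\}.
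\]
The hitting set is $\cH=\cH_0$.
\end{construct}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by downward induction that $\cH_i$ hits every nonzero $g\in\cC$ of degree at most $D_i$. For $i=J$, the polynomial $g$ is a nonzero constant.

Let $i<J$, and choose $\alpha\in\cT_B$ with $\mult_\alpha(g)\le D_{i+1}$. Let $g'$ be the lowest nonzero homogeneous part of $g(\alpha+x)$. It is obtained by a shift followed by taking the $\one$-face, so $g'\in\cC$ by Lemma~\ref{lem:closure}. Its degree is at most $D_{i+1}$, so $g'(\beta)\ne0$ for some $\beta\in\cH_{i+1}$. The value $g'(\beta)$ is a coefficient of the univariate polynomial $g(\alpha+z\beta)$, which has degree at most $n$. Hence this polynomial is nonzero at one of $\gamma_1,\ldots,\gamma_{n+1}$. Since $D_0=n$, the set $\cH$ hits all of $\cC$.

The size of $\cH$ is at most $(3\cdot2^{3B}(n+1))^J=2^{O(\sigma\ell^4)}$. The construction needs only $2^B$ distinct field elements, and it takes $2^{O(\sigma\ell^4)}$ field operations. In characteristic zero we take $\gamma_j=j$, and then all coordinates are integers with $2^{O(B)}$ bits. Over a small finite field, an extension of size between $2^B$ and $2^{2B}$ can be found by exhaustive search within the same time bound.
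\end{proof}

Corollary~\ref{cor:delta} follows by substituting $s=2^{n^\delta}$ and $s=n^{O(1)}$.

\section{Lower Bounds for Depth-3 Multilinear Formulas}\label{sec:lower}

We use the argument of Heintz and Schnorr \cite{HS80} and Agrawal \cite{Agr05}. The point is that $\ell$ depends only on the ratio $n/\sigma$, and so is bounded when $s$ is exponential in $n$.

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
Let $s=\lfloor2^{\epsilon n}\rfloor$. For large $n$ we have $\epsilon n\le\sigma\le2\epsilon n$, and so $\ell\le\lceil\log\log(4+1/\epsilon)\rceil$. If $\epsilon$ is a small enough absolute constant, then the hitting set of Theorem~\ref{thm:main} has at most $2^{n/2}$ points. We may take these points over the prime field $\F_0$ of $\F$, or over an extension of $\F_0$ of degree $O(n)$.

Requiring a multilinear polynomial over $\F_0$ to vanish on the hitting set imposes $O(n2^{n/2})$ homogeneous linear equations over $\F_0$ on its $2^n$ coefficients. A nonzero solution $f$ exists and can be found in time $2^{O(n)}$. By the hitting property, $f\notin\cC_{n,s}$.
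\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

The main remaining question is whether depth-$3$ multilinear formulas have explicit hitting sets of size polynomial in $n$ and $s$. Our exponent $\ell^4$ comes from the case of low degree: there are $O(\ell)$ shifts, each needs $O(\ell)$ faces, and each face costs $O(\ell^2\sigma)$. Sharpening Proposition~\ref{prop:ball} might lower the power. A polynomial bound seems to need a different idea, because each face depends on the previous ones and is enumerated separately. The derivation method of \cite{BLM26} avoids such rounds for polynomials with few independent partial derivatives, and it would be interesting to combine it with Lemma~\ref{lem:rank}.

We have not addressed the depth-$4$ and regular formulas that are also treated in \cite{OSV}. Extending Theorem~\ref{thm:main} to depth $4$, with $s$ the size of the formula, would have strong consequences. As in Section~\ref{sec:lower}, it would give a $2^{\Omega(n)}$ lower bound for depth-$4$ multilinear formulas. By the depth reduction of Kumar, Oliveira and Saptharishi \cite{KOS19}, this would give a super-polynomial lower bound for syntactically multilinear circuits. A more modest goal is to obtain almost polynomial size hitting sets for depth-$4$ multilinear formulas of bounded bottom fan-in.

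\end{document}
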